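\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[A universal limit for processes conditioned to stay positive]{On a universal limit for random walks and L\'evy processes conditioned to stay positive, and some extensions of the ballot theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-monotone real random walk or L\'evy process can be conditioned to stay positive up to a large deterministic time. The conditional laws converge to an explicit, possibly defective, Doob transform, with no assumption on moments, tails or periodicity. This follows from a universality theorem: all constraints on the terminal value which have a subexponential cost lead to the same limit. Unless the process drifts to $-\infty$, this limit is a restriction of a $\sigma$-finite measure of the kind attached by Najnudel and Nikeghbali to submartingales of class $(\Sigma)$. We also obtain a ballot theorem for arbitrary increments. Whenever the survival probability decays exponentially, we give its exact asymptotics and, in the non-lattice case, the Yaglom limit. Finally, we prove ratio limit theorems for the killed transition probabilities and the first passage times of all aperiodic walks on the integers.
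\end{abstract}
\maketitle

\section{Introduction}

Our point of departure is the article \cite{NN} of Najnudel and Nikeghbali. Answering a question of Madan, Roynette and Yor \cite{MRY}, they consider a nonnegative submartingale $Y$ whose increasing process is continuous and grows only on the zeros of $Y$ (the class $(\Sigma)$). Under a hypothesis on the filtration, they construct a $\sigma$-finite measure $\QQ$ such that
\begin{equation}\label{master}
\QQ[F\,\one_{g\le s}]=\EE[F\,Y_s]
\end{equation}
for all bounded $\FF_s$-measurable $F$, where $g$ is the last zero of $Y$. Measures of this type had appeared in \cite{NRY}, where they describe the limits of a large family of penalisations of Wiener measure.

One of the basic examples in \cite{NN} is the draw-down, which we turn upside down. For a process $X$ started at zero, put
$$D_t=-\inf_{s\le t}X_s,\qquad U_t=X_t+D_t .$$
If $X$ is a martingale without negative jumps, then $U$ is of class $(\Sigma)$. The simplest associated penalisation is the conditioning by $\{D_t\le x\}$, that is, by the event that $x+X$ stays nonnegative up to time $t$. The measure $\QQ$ provides a candidate for the limit as $t\to\infty$, but it does not show that a limit exists. Convergence theorems such as those of \cite{NN2,YYY} rest on an asymptotic formula for the normalising constant, and so on scaling or regular variation. Without such assumptions, $t$ is usually replaced by a random time \cite{CD,TY}. To our knowledge, the two questions below have remained open in general, even for random walks and L\'evy processes.

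\smallskip
\noindent\textbf{Problem 1:} for which $X$ do the laws $\PP(\,\cdot\mid D_t\le x)$ converge as $t\to\infty$?

\smallskip
\noindent\textbf{Problem 2:} what happens if $X_t$ is also constrained? In particular, is there a ballot theorem, or a limit law for $X_t$ given $D_t\le x$ (a Yaglom limit), without regularity assumptions on the increments?

\smallskip
Bertoin and Doney \cite{BD1} solved Problem 1 for random walks which do not drift to $-\infty$; see also the recent survey \cite{DW}. For a drift to $-\infty$, the known results cover particular classes:
\begin{itemize}
\item processes whose Laplace transform has its minimum inside its domain (Iglehart \cite{I}, Hirano \cite{H}), and Markov chains with bounded jumps (Kesten \cite{K});
\item processes whose right tail is regularly varying, possibly after an exponential change of measure \cite{D1,BD1,BD2,KP};
\item more generally, processes for which $\PP(X_t\ge0)/t$ is assumed to be convolution equivalent (Denisov and Shneer \cite{DS}).
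\end{itemize}
For Problem 2, sharp ballot theorems are known in the domain of attraction of a stable law \cite{AD1,CC}. Doney \cite{D2} proved a ratio limit theorem for first passage times when the right tail is locally subexponential. Alili and Doney \cite{AD2} determined the space-time Martin boundary of the killed walk when the Laplace transform is finite on an interval.

We show that the convergence requires none of these assumptions. Let $X$ be any non-monotone random walk or L\'evy process, and let $V$ be the renewal function of its descending ladder heights. Our main result, Theorem \ref{main}, concerns arbitrary functions $g_t$ with values in $[0,1]$. It states that as soon as $\EE[g_t(X_t);D_t\le x]=e^{-o(t)}$,
\begin{equation}\label{intro}
\frac{\EE[F\,g_t(X_t);\,D_t\le x]}{\EE[g_t(X_t);\,D_t\le x]}\;\underset{t\to\infty}{\longrightarrow}\;\frac{\EE[F\,V(x+X_s);\,D_s\le x]}{V(x)}
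\end{equation}
for all bounded $\FF_s$-measurable $F$ which vanish when $X_s$ is large. The limit does not depend on $g_t$. An Esscher transform always reduces Problem 1 to this situation, so its answer is: \emph{for all $X$}. The same tools answer Problem 2. The results are confined to dimension one, and give no rate of convergence. When $\PP(D_t\le x)$ decays subexponentially we obtain ratio limits, but we do not claim an asymptotic equivalent.

The proof borrows three classical ingredients. The first is a consequence of the Wiener--Hopf factorisation. It is the first step of the stick-breaking description of the convex minorant \cite{PU,GM}, and is close to the identity of \cite{AD1}. The second is the idea, due to Chung and Erd\H{o}s \cite{CE} and developed by Stone \cite{St}, that a conditioning of subexponential cost does not affect the law of a few increments. The third is the Littlewood--Offord inequality \cite{E}. We combine them into an estimate which is uniform over the terminal constraint, and then identify the limit by exchanging the descending parts of two pieces of trajectory. No asymptotic formula for the normalising constant is needed. The plan is the following:
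\begin{itemize}
\item Section 2 contains the estimates on bridges, the main theorem and the ballot theorem;
\item Section 3 applies them to survival up to a fixed time, to walks on the integers, and to penalisations of the draw-down, where we return to the measure $\QQ$.
\end{itemize}

\section{Description of the limit measure}

Throughout, $X$ is either a L\'evy process, with time set $\TT=\RR_+$, or a random walk, with $\TT=\{0,1,2,\dots\}$. It is realised on the canonical space, with natural filtration $(\FF_s)$ and $X_0=0$. Our only assumption is that $X$ is not monotone:
$$\PP(X_1>0)>0,\qquad \PP(X_1<0)>0 .$$
All times belong to $\TT$. The notation $\int_a^b du$ stands for the integral over $\TT\cap[a,b)$, with respect to Lebesgue measure or counting measure. We write $X^{(u)}=(X_{u+v}-X_u)_{v\in\TT}$, and $D^{(u)},U^{(u)}$ for the corresponding functionals. A \emph{weight} is a Borel function from $\RR$ to $[0,1]$. The positive constants $C,c$ may change from line to line, but never depend on the weights or on the time horizon.

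\subsection{Some estimates on bridges}

We begin with two exact identities.

\begin{lemma}\label{WH}
{\rm (a)} For $0<u\le t$ and every Borel function $G\ge0$,
$$u\,\EE[G(D_u,U_u,X_t)]=\int_0^u\EE\big[G\big(D_v+(X_u-X_v)^-,\,U_v+(X_u-X_v)^+,\,X_t\big)\big]\,dv .$$
{\rm (b)} The image of $du\,dv\,d\PP$ by $(u+v,\,D_u,\,U_u,\,D^{(u)}_v,\,U^{(u)}_v)$ is invariant under the exchange of the second and fourth coordinates.
\end{lemma}

\begin{proof}
For $q>0$ and $a,b\ge0$, let $\Phi(q,a,b)=\int_0^\infty e^{-qu}\,\EE[e^{-aD_u-bU_u}]\,du$. The Wiener--Hopf factorisation (\cite{Sp}, \cite[Section 45]{Sa}) states that
\begin{equation}\label{factor}
\Phi(q,a,b)=\Phi(q,0,0)\exp\Big(\int_{k>0}\frac{e^{-qk}}{k}\big(\EE[e^{-aX_k^--bX_k^+}]-1\big)\,dk\Big).
\end{equation}
The exponent is the sum of a function of $(q,a)$ and a function of $(q,b)$. Hence $\Phi(q,a,b)\Phi(q,a',b')$ is symmetric in $a$ and $a'$, which is (b).

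For both time sets, $-\partial_q\log\Phi(q,0,0)=\int_{k>0}e^{-qk}dk$. Therefore
$$-\partial_q\Phi(q,a,b)=\Phi(q,a,b)\int_{k>0}e^{-qk}\,\EE[e^{-aX_k^--bX_k^+}]\,dk .$$
Inverting the transform in $q$ gives (a) for $G(d,y,\cdot)=e^{-ad-by}$. In continuous time this holds for almost every $u$, and then for every $u$ by continuity. So (a) holds whenever $G$ does not depend on its third argument. Finally, on both sides of (a) the second argument minus the first equals $X_u$, and $X_t-X_u$ is independent of $\FF_u$. The general case follows.
\end{proof}

The inequality $D_u+(X_t-X_u)^-\le x$ means that $D_u\le x$ and $U_u\le x+X_t$. Thus (a) gives, for every weight $w$,
\begin{equation}\label{cycle}
t\,\EE[w(X_t);\,D_t\le x]=\int_0^t\EE[w(X_t);\,D_u\le x,\ U_u\le x+X_t]\,du .
\end{equation}

The next two lemmas describe the increments of $X$ when the terminal value is weighted.

\begin{lemma}\label{average}
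Let $s>0$ and $\varepsilon>0$. There exist $C,c$ with the following property. Let $(\Psi_y)_{y\in\RR}$ be a jointly measurable family of $\FF_s$-measurable variables with values in $[0,1]$, monotone in $y$, and let $\psi(y)=\EE[\Psi_y]$. Then for all $\ell\ge s$, all weights $w$ and all Borel functions $\eta$,
$$\big|\EE\big[w(X_\ell)\big(\Psi_{\eta(X_\ell)}-\psi(\eta(X_\ell))\big)\big]\big|\le\varepsilon\,\EE[w(X_\ell)]+Ce^{-c\ell}.$$
\end{lemma}

\begin{proof}
Let $n=\lfloor\ell/s\rfloor$. Permuting the first $n$ blocks of increments of length $s$ preserves $\PP$ and $X_\ell$. We may therefore replace $\Psi_y$ by the average $\overline\Psi_y=n^{-1}\sum_{i<n}\Psi_y(X^{(is)})$. By monotonicity, the bound $\sup_y|\overline\Psi_y-\psi(y)|\le\varepsilon$ follows from the control of $O(1/\varepsilon)$ averages, namely those of $\Psi_y$ and of its one-sided limits at the quantiles of $\psi$. By Hoeffding's inequality it fails with probability at most $Ce^{-cn}$.
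\end{proof}

\begin{lemma}\label{spread}
There exist $C,c$ such that for all $0<k<\ell$, all $L\ge1$ and all weights $w$,
$$\EE[w(X_\ell);\,|X_k|\le L]\le\frac{CL}{\sqrt{\min(k,\ell-k)}}\,\EE[w(X_\ell)]+Ce^{-c\ell}.$$
\end{lemma}

\begin{proof}
We may assume that $m=\lfloor\min(k,\ell-k)\rfloor\ge4$. Let $p>0$ and $a>0$ be such that $\PP(X_1\ge a)\ge2p$ and $\PP(X_1\le-a)\ge2p$. Cut each of $[0,k]$ and $[k,\ell]$ into unit intervals and a remainder of length less than one. This gives $n\ge\ell-2$ unit increments. Outside an event of probability at most $Ce^{-c\ell}$, at least $pn$ of them are $\ge a$ and at least $pn$ are $\le-a$.

Condition on the unordered list of the unit increments and on the two remaining increments, and suppose that the list has this property. Then $X_\ell$ is determined and the order of the list is uniform. Form $m$ disjoint pairs, each consisting of a unit interval of $[0,k]$ and a unit interval of $[k,\ell]$. Let $N$ be the number of pairs carrying one increment $\ge a$ and one increment $\le-a$. Each pair has this property with probability at least $2p^2$, and the covariance for two distinct pairs is at most $C/n$. So $N$ has variance at most $Cm$, and $N\ge p^2m$ outside an event of probability at most $C/m$.

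Now condition further on the unordered content of each pair and on the unpaired increments. Then $X_k$ is a constant plus a sum $\sum_{i\le m}\pm d_i$ with independent fair signs, where $N$ of the $d_i$ are at least $a$. By the Littlewood--Offord inequality \cite{E}, the probability that $|X_k|\le L$ is at most $CL/\sqrt N$.
\end{proof}

For $z,y\ge0$, define
$$K(z,y)=\int_0^\infty\PP(D_v\le z,\ U_v\le y)\,dv .$$
The following proposition is our main estimate. It says that this expected occupation time is almost unchanged by a constraint on a distant terminal value.

\begin{proposition}\label{key}
{\rm (i)} There exist $C,c$ such that for all $L\ge1$, $\ell>0$ and all weights $w$,
$$\int_0^\ell\EE[w(X_\ell);\,D_v\le L,\ U_v\le L]\,dv\le CL^2\,\EE[w(X_\ell)]+Ce^{-c\ell}.$$
In particular, $K(L,L)\le CL^2$.

{\rm (ii)} Let $L\ge1$, $z\in[0,L]$ and $\varepsilon>0$. There exist an integer $M$ and $C,c$ such that for all $\ell\ge\ell'\ge M$, all weights $w$ and all Borel functions $\eta:\RR\to[0,L]$,
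$$\Big|\int_0^{\ell'}\EE[w(X_\ell);\,D_v\le z,\ U_v\le\eta(X_\ell)]\,dv-\EE\big[w(X_\ell)K(z,\eta(X_\ell))\big]\Big|\le\varepsilon\,\EE[w(X_\ell)]+Ce^{-c\ell}.$$
\end{proposition}

\begin{proof}
Put $f(v)=\EE[w(X_\ell);D_v\le L,U_v\le L]$. Let $M\ge1$ be an integer with $M<\ell$, and let $\delta\in(0,1/2]$. By Lemma \ref{WH}(a),
$$\int_M^\ell f(u)\,du\le\int_0^\ell dv\int_{\{v<u<\ell,\ u\ge M\}}\frac{du}{u}\;\EE\big[w(X_\ell);\,D_v\le L,\ U_v\le L,\ |X_u-X_v|\le L\big].$$
If $v>(1-\delta)\ell$, the inner integral is at most $2\delta f(v)$. If $v\le(1-\delta)\ell$, put $k=u-v$ and $n=\ell-v\ge\delta\ell$, and apply Lemma \ref{spread} to $X^{(v)}$, conditionally on $\FF_v$. The expectation is then at most $CL\min(k,n-k)^{-1/2}f(v)+Ce^{-c\delta\ell}$. Moreover $u\ge\max(k,M)$, and
$$\int_{0<k<n}\frac{dk}{\max(k,M)\sqrt{\min(k,n-k)}}\le\frac{6}{\sqrt M}.$$
We obtain, with constants depending only on the law of $X$,
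\begin{equation}\label{tail}
\int_M^\ell f(u)\,du\le\Big(\frac{C_0L}{\sqrt M}+2\delta\Big)\int_0^\ell f(u)\,du+C\ell^2e^{-c\delta\ell}.
\end{equation}

Take $\delta=1/8$ and $M=\lceil(4C_0L)^2\rceil$. The factor in parentheses is then at most $1/2$. Since $f\le\EE[w(X_\ell)]$, this proves the inequality in (i), which is obvious for $\ell\le M$. The bound on $K$ follows by taking $w=1$ and letting $\ell\to\infty$.

For (ii), use (i) and \eqref{tail} to choose $\delta$ small and $M$ large, so that
$$\int_M^\ell f(u)\,du\le\frac\varepsilon3\,\EE[w(X_\ell)]+Ce^{-c\ell},\qquad\int_M^\infty\PP(D_v\le L,\ U_v\le L)\,dv\le\frac\varepsilon3 .$$
It remains to compare the integrals over $[0,M)$. This is Lemma \ref{average}, with $s=M$, with $\varepsilon/(3M)$ in place of $\varepsilon$, and with $\Psi_y=M^{-1}\int_0^M\one_{\{D_v\le z,\,U_v\le y\}}\,dv$.
\end{proof}

By (i), $\Phi(0,a,b)$ is finite for $a,b>0$. It is the Laplace transform of the measure with distribution function $K$. Letting $q\to0$ in \eqref{factor}, we see that this measure is a product:
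\begin{equation}\label{product}
K(z,y)=V(z)\,\widehat V(y).
\end{equation}
The factors $V$ and $\widehat V$ are nondecreasing, right-continuous and positive on $(0,\infty)$. By the same formula they are, up to constants, the usual renewal functions of the descending and ascending ladder heights. We fix any normalisation for which \eqref{product} holds.

We call $x$ \emph{admissible} if $x>0$, or if $x=0$ and the time is discrete. For such $x$ we have $K(x,x)>0$.

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $x\ge0$, and let $(g_t)$ be weights such that
$$Z_t:=\EE[g_t(X_t);\,D_t\le x]\qquad\text{satisfies}\qquad t^{-1}\log Z_t\underset{t\to\infty}{\longrightarrow}0 .$$
Then $V(x)>0$, and for all $s>0$ and $L>0$,
$$\frac{1}{Z_t}\,\EE[F\,g_t(X_t);\,D_t\le x]\;\underset{t\to\infty}{\longrightarrow}\;\frac{1}{V(x)}\,\EE[F\,V(x+X_s);\,D_s\le x],$$
uniformly over the $\FF_s$-measurable variables $F$ with values in $[0,1]$ which vanish on $\{X_s>L\}$.
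\end{theorem}

\begin{remark}\label{mass}
The function $V$ is invariant for the process killed below zero if $X$ does not drift to $-\infty$ (see \cite{BD1,CD}). The limit is then a probability measure, so the convergence holds in total variation on $\FF_s$, with no restriction on $F$. If $X$ drifts to $-\infty$, then $V$ is proportional to the expected lifetime and is not invariant. The missing mass corresponds to $X_s$ tending to $+\infty$ under the conditioning.
\end{remark}

\begin{proof}
For $z\ge0$, define
$$f_z(u)=\EE[g_t(X_t);\,D_u\le z,\ U_u\le x+X_t],\qquad W_t(z)=\int_0^tf_z(u)\,du .$$
By \eqref{cycle}, $W_t(x)=tZ_t=e^{-o(t)}$. In particular $K(x,y)>0$ for some $y$, so $V(x)>0$. Lemma \ref{WH}(a) gives $uf_z(u)\le\int_0^uf_z(v)\,dv$. Hence the mean of $f_z$ over $[0,u)$ is nonincreasing in $u$, and
\begin{equation}\label{cesaro}
\int_0^Tf_z(u)\,du\ge\frac Tt\,W_t(z),\qquad T\le t .
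\end{equation}
We fix $\varepsilon>0$ and $\delta\in(0,1/4)$, and put $T=\lfloor(1-\delta)t\rfloor$. We write $r_t$ for any quantity bounded by $Cte^{-c\delta t}$. It is negligible with respect to $W_t(x)$.

\smallskip
\emph{First step.} We show that for every $z\ge0$,
\begin{equation}\label{ratioW}
\frac{W_t(z)}{W_t(x)}\underset{t\to\infty}{\longrightarrow}\frac{V(z)}{V(x)} .
\end{equation}
For $z,z'\ge0$, consider
$$J(z,z')=\iint_{u+v<T}\EE\big[g_t(X_t);\,D_u\le z,\ U_u\le x+X_t,\ D^{(u)}_v\le z',\ U^{(u)}_v\le1\big]\,du\,dv .$$
We have
$$X_t=U_u+U^{(u)}_v-\big(D_u+D^{(u)}_v\big)+(X_t-X_{u+v}).$$
The last term is independent of the others, and its law depends on $(u,v)$ only through $u+v$. Lemma \ref{WH}(b) therefore gives the exact symmetry
$$J(z,z')=J(z',z).$$

Now estimate the integral in $v$ by Proposition \ref{key}(ii), applied to $X^{(u)}$ conditionally on $\FF_u$. We take the level $z'$, the function $\eta\equiv1$, the horizon $\ell=t-u\ge\delta t$, and the weight
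\begin{equation}\label{weight}
w(y)=g_t(X_u+y)\,\one_{\{U_u\le x+X_u+y\}} .
\end{equation}
For $u\le T-M$ we take $\ell'=T-u$ and get a two-sided bound. For $T-M<u<T$ we take $\ell'=M$ and get an upper bound. Using \eqref{cesaro} at time $T-M$, we obtain for large $t$
$$(1-2\delta)\big(K(z',1)-\varepsilon\big)^+\,W_t(z)-r_t\le J(z,z')\le\big(K(z',1)+\varepsilon\big)W_t(z)+r_t .$$
Apply this to the pairs $(z,x)$ and $(x,z)$, and use the symmetry of $J$. Letting $t\to\infty$ and then $\varepsilon,\delta\to0$ shows that $W_t(z)/W_t(x)$ tends to $K(z,1)/K(x,1)$. This is \eqref{ratioW}.

\smallskip
\emph{Second step.} Let $F$ be as in the statement, and put
$$\Psi_d=F\,\one_{\{D_s\le x,\ d\le x+X_s\}},\qquad\psi(d)=\EE[\Psi_d].$$
This family is monotone in $d$ and vanishes for $d>x+L$. Apply \eqref{cycle} to $X^{(s)}$, conditionally on $\FF_s$, with the level $x+X_s$:
$$(t-s)\,\EE[F\,g_t(X_t);\,D_t\le x]=\int_0^{t-s}\EE\big[g_t(X_t)\,\Psi_{D^{(s)}_u};\ U^{(s)}_u\le x+X_t\big]\,du .$$
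Exchanging the first two blocks of increments, of lengths $s$ and $u$, preserves $\PP$ and $X_t$. So the right-hand side equals
$$\int_0^{t-s}\EE\big[g_t(X_t)\,\Psi_{D_u}(X^{(u)});\ U_u\le x+X_t\big]\,du .$$

For $u<T$, apply Lemma \ref{average} to $X^{(u)}$, conditionally on $\FF_u$ and on the event $\{D_u\le x+L\}$, with the weight \eqref{weight}. It replaces $\Psi_{D_u}(X^{(u)})$ by $\psi(D_u)$, with an error at most $\varepsilon f_{x+L}(u)+Ce^{-c\delta t}$. Both before and after this replacement, the integrand is bounded by $f_{x+L}(u)$. By \eqref{cesaro}, the values $u\ge T$ thus contribute at most $2\delta W_t(x+L)$ for large $t$. Finally, by Fubini's theorem,
$$\int_0^t\EE[g_t(X_t)\,\psi(D_u);\ U_u\le x+X_t]\,du=\EE[F\,W_t(x+X_s);\,D_s\le x].$$
We have proved that, uniformly in $F$,
$$\big|(t-s)\,\EE[F\,g_t(X_t);D_t\le x]-\EE[F\,W_t(x+X_s);D_s\le x]\big|\le(\varepsilon+2\delta)\,W_t(x+L)+r_t .$$
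Divide by $W_t(x)=tZ_t$. Since $W_t$ is nondecreasing, \eqref{ratioW} and dominated convergence show that $W_t(x+X_s)/W_t(x)$ tends to $V(x+X_s)/V(x)$ in $L^1$ on the event $\{D_s\le x,\,X_s\le L\}$. We conclude by letting $\varepsilon$ and $\delta$ tend to zero.
\end{proof}

The hypothesis of the theorem can be checked on the unconditioned process. If $x$ is admissible, then \eqref{cycle} and Proposition \ref{key}(ii) with $\eta\equiv x$ give, for large $t$ and all weights $g$,
\begin{equation}\label{lower}
t\,\EE[g(X_t);\,D_t\le x]\ge\tfrac12K(x,x)\,\EE[g(X_t);\,X_t\ge0]-Ce^{-ct}.
\end{equation}

\subsection{An extension of the ballot theorem}

When the terminal value is confined to a bounded set, we also obtain the normalising constant.

\begin{theorem}\label{ballot}
Let $x\ge0$ and $L>0$. Let $(B_t)$ be Borel subsets of $[0,L]$ such that $\PP(x+X_t\in B_t)=e^{-o(t)}$. Then, as $t\to\infty$,
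$$t\,\PP(D_t\le x\mid x+X_t\in B_t)=V(x)\,\EE\big[\widehat V(x+X_t)\mid x+X_t\in B_t\big]+o(1).$$
\end{theorem}

\begin{proof}
Combine \eqref{cycle}, \eqref{product} and Proposition \ref{key}(ii), with $w(y)=\one_{B_t}(x+y)$ and $\eta(y)=x+y$ on the support of $w$.
\end{proof}

\section{Some examples}

Let $\varphi(\lambda)=\EE[e^{\lambda X_1}]\in(0,\infty]$. When $\varphi(\lambda)<\infty$, we denote by $\PP^\lambda$ the Esscher transform, whose density on $\FF_t$ is $e^{\lambda X_t}\varphi(\lambda)^{-t}$. Under $\PP^\lambda$, $X$ is again a non-monotone random walk or L\'evy process. We write $V^\lambda$ and $\widehat V^\lambda$ for the corresponding functions in \eqref{product}.

\subsection{The case of survival up to a fixed time}

The function $\varphi$ is lower semicontinuous, strictly convex where it is finite, and tends to infinity at $+\infty$. So it has a unique minimiser $\theta$ on $[0,\infty)$. We put
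$$e^{-\gamma}=\varphi(\theta),\qquad h(z)=e^{\theta z}\,V^\theta(z).$$
Thus $\gamma\ge0$, and $\gamma>0$ if and only if $\theta>0$. The Cram\'er--Chernoff theorem, which needs no moment assumption (see \cite[Section 2.2]{DZ}), gives $\PP(X_t\ge0)=e^{-\gamma t+o(t)}$. The passage from integer to real times uses only that $\inf_{1\le r\le2}\PP(X_r>0)>0$. Hence
\begin{equation}\label{pt}
p_t:=\EE^\theta[e^{-\theta X_t};\,X_t\ge0]=e^{\gamma t}\,\PP(X_t\ge0)=e^{-o(t)} .
\end{equation}
We can now solve Problem 1.

\begin{theorem}\label{survival}
Let $X$ be any non-monotone random walk or L\'evy process, and let $x$ be admissible. For all $s,L>0$,
$$\EE[F\mid D_t\le x]\;\underset{t\to\infty}{\longrightarrow}\;\frac{e^{\gamma s}}{h(x)}\,\EE[F\,h(x+X_s);\,D_s\le x],$$
uniformly over the $\FF_s$-measurable $F$ with values in $[0,1]$ which vanish on $\{X_s>L\}$. If $X$ does not drift to $-\infty$ under $\PP^\theta$, the convergence holds in total variation on $\FF_s$.
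\end{theorem}

\begin{proof}
With the weight $g(y)=e^{-\theta(x+y)}\one_{\{y\ge-x\}}$, we have
$$\EE[F;\,D_t\le x]=e^{\theta x-\gamma t}\,\EE^\theta[F\,g(X_t);\,D_t\le x].$$
By \eqref{lower} and \eqref{pt}, Theorem \ref{main} applies under $\PP^\theta$. It remains to write the limit under $\PP$, and to use Remark \ref{mass}.
\end{proof}

The next result compares different starting points and describes the terminal value. We call $X$ \emph{non-lattice} if the law of $X_1$ is not carried by a set of the form $a+b\mathbb Z$.

\begin{theorem}\label{yaglom}
Let $x$ and $z$ be admissible, and let $s\in\TT$.
\begin{enumerate}
\item If $\theta=0$, or if $X$ is non-lattice, then
\begin{equation}\label{ratio}
\frac{\PP(D_{t-s}\le z)}{\PP(D_t\le x)}\;\underset{t\to\infty}{\longrightarrow}\;e^{\gamma s}\,\frac{h(z)}{h(x)} .
\end{equation}
\item If $\theta=0$, then $\PP(X_t\le L\mid D_t\le x)\to0$ for every $L$.
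\item If $\theta>0$, then uniformly over the Borel sets $B\subset\RR_+$,
$$t\,\PP(D_t\le x,\ x+X_t\in B)=V^\theta(x)\,\EE\big[\widehat V^\theta(x+X_t);\,x+X_t\in B\big]+o\big(\PP(X_t\ge0)\big).$$
\item If $\theta>0$ and $X$ is non-lattice, put $\kappa=\int_0^\infty e^{-\theta y}\,\widehat V^\theta(y)\,dy$. Then
$$\PP(D_t\le x)\sim\theta\kappa\,h(x)\,\frac{\PP(X_t\ge0)}{t},$$
and the law of $x+X_t$ given $D_t\le x$ converges weakly to the law with density $\kappa^{-1}e^{-\theta y}\,\widehat V^\theta(y)$ on $\RR_+$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first record some inequalities for the law $\mu_t$ of $X_t$ under $\PP^\theta$. Fix $r>0$, $\varepsilon>0$ and an interval $A$ with $\mu_r(A)>0$. For every interval $B$ and $t\ge r$, independence gives
$$\PP^\theta(X_r\in A,\,X_t\in B)\le\mu_r(A)\,\mu_{t-r}(B-A),\qquad\mu_r(A)\,\mu_{t-r}(B)\le\PP^\theta(X_r\in A,\,X_t\in B+A).$$
By Lemma \ref{average} with $\Psi=\one_{\{X_r\in A\}}$, it follows that, uniformly in $B$,
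\begin{equation}\label{shift}
\begin{split}
\mu_t(B)&\le(1+\varepsilon)\,\mu_{t-r}(B-A)+Ce^{-ct},\\
\mu_{t-r}(B)&\le(1+\varepsilon)\,\mu_t(B+A)+Ce^{-ct}.
\end{split}
\end{equation}
For large $r$, the support of $\mu_r$ contains points which are far apart. Use \eqref{shift} with small intervals around two such points. We find arbitrarily large $a$ such that, for every $\varepsilon>0$ and both signs, uniformly in $B$,
\begin{equation}\label{shift2}
\mu_t(B)\le(1+\varepsilon)\,\mu_t(B\pm[a,2a])+Ce^{-ct}.
\end{equation}

\smallskip
\emph{The case $\theta=0$.} Applying \eqref{shift2} to half-lines and using \eqref{pt}, we get
\begin{equation}\label{flat}
\PP(X_t\ge y)\sim\PP(X_t\ge0),\quad\text{locally uniformly in }y .
\end{equation}
Take $g_t=1$ in the proof of Theorem \ref{main}, and indicate the dependence on $x$ by a superscript. For every $z\ge0$,
$$f^x_z(u)=\PP(D_u\le z,\ X_t-X_u\ge D_u-x).$$
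By \eqref{flat}, $f^x_z(u)=(1+o(1))f^z_z(u)$, uniformly for $u\le(1-\delta)t$. Then \eqref{cesaro} shows that
$$W^x_t(z)=(1+o(1))\,W^z_t(z)=(1+o(1))\,t\,\PP(D_t\le z).$$
So \eqref{ratioW} gives \eqref{ratio} for $s=0$ and all $z\ge0$.

For $s>0$, the Markov property and the case $s=0$ give
$$\frac{\PP(D_t\le x,\ X_s\le L)}{\PP(D_{t-s}\le x)}\longrightarrow\frac{\EE[V(x+X_s);\,D_s\le x,\ X_s\le L]}{V(x)},$$
which is positive for large $L$. By Theorem \ref{survival}, the limit is the same when the denominator is $\PP(D_t\le x)$. This completes the proof of \eqref{ratio} for $\theta=0$.

Finally, by \eqref{cycle}, Proposition \ref{key}(i) and \eqref{flat},
$$t\,\PP(D_t\le x,\ X_t\le L)\le C\,\PP(-x\le X_t\le L)+Ce^{-ct}=o(p_t).$$
Together with \eqref{lower}, this proves (2).

\smallskip
\emph{The case $\theta>0$.} Let $m_t(y)=\mu_t([-y,y])$, with $m_t(y)=0$ for $y<0$. Apply \eqref{shift2} to $[2a,y]$ with the minus sign, and to $[-y,0)$ with the plus sign. Since $\mu_t([0,2a])\le e^{2a\theta}p_t$ and $e^{-ct}=o(p_t)$, we get
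$$m_t(y)\le(1+\varepsilon)\,m_t(y-a)+Cp_t$$
for large $t$. Choosing $\varepsilon$ small and iterating, we obtain
\begin{equation}\label{dom}
\mu_t([-y,y])\le Ce^{\theta y/2}\,p_t,\qquad y\ge0 .
\end{equation}

After multiplication by $e^{\gamma t}$, statement (3) reads
$$t\,\EE^\theta[e^{-\theta X_t};\,D_t\le x,\ x+X_t\in B]=V^\theta(x)\,\EE^\theta\big[e^{-\theta X_t}\widehat V^\theta(x+X_t);\,x+X_t\in B\big]+o(p_t).$$
For $B\subset[0,L]$, this follows from \eqref{cycle}, Proposition \ref{key}(ii) and \eqref{dom}. Now let $B\subset(L,\infty)$, where $L\ge\max(x,1)$ is an integer. Split according to $x+X_t\in(j,j+1]$, and use \eqref{cycle} and Proposition \ref{key}(i). The left-hand side and the main term on the right are both at most
$$C\sum_{j\ge L}e^{-\theta j}\big(j^2m_t(j+1)+e^{-ct}\big)\le Ce^{-\theta L/3}\,p_t .$$
This proves (3).

Suppose in addition that $X$ is non-lattice, and let $r>0$. By \eqref{dom} and \eqref{shift}, every sequence of times tending to infinity has a subsequence along which $\mu_t/p_t$ and $\mu_{t-r}/p_t$ converge vaguely, say to $\mu$ and $\mu'$. Let $A$ shrink to a point $b$ of the support of $\mu_r$ in \eqref{shift}, and let $\varepsilon\to0$. We find that $\mu(\,\cdot+b)=\mu'$. So $\mu$ is invariant under all differences of points of this support, and these generate a dense subgroup of $\RR$. Hence $\mu=\mu'$ is a multiple of Lebesgue measure. By \eqref{dom}, $\int_0^\infty e^{-\theta y}\mu(dy)=1$. Consequently
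$$\mu_t(dy)/p_t\longrightarrow\theta\,dy\quad\text{vaguely},\qquad p_{t-r}/p_t\longrightarrow1 .$$
The function $\widehat V^\theta$ is monotone and grows at most quadratically. So (4) follows from (3) and \eqref{dom}. Then \eqref{ratio} follows from (4) and $p_{t-s}/p_t\to1$.
\end{proof}

The form of the asymptotics in (4) is the one found in \cite{DS}. The theorem shows that it is valid for every non-lattice process whose survival probability decays exponentially. Together, (2) and (4) show that a non-lattice process has a Yaglom limit exactly in this case.

\subsection{The case of aperiodic walks on the integers}

Let $X$ be an integer-valued walk which is aperiodic, in the sense that for each integer $z$, $\PP(X_n=z)>0$ for all large $n$. For integers $x,y\ge0$, put
$$q_n(x,y)=\PP(x+X_n=y,\ D_n\le x),\qquad\tau_x=\min\{n:\,x+X_n<0\}.$$
For $v$ in the interior of the convex hull of the support of $X_1$, let $\lambda(v)$ be the minimiser of $\log\varphi(\lambda)-\lambda v$ over $\RR$. The value $v=0$ is always allowed. If $\varphi$ is infinite away from zero, then $\lambda(v)=0$.

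\begin{corollary}\label{lattice}
Let $x,z\ge0$ and $s$ be integers.
\begin{enumerate}
\item If $y_n\ge0$ are integers with $y_n/n\to v$ as above, and $\lambda=\lambda(v)$, then
$$\frac{q_{n-s}(z,y_n)}{q_n(x,y_n)}\longrightarrow\varphi(\lambda)^{-s}\,e^{\lambda(z-x)}\,\frac{V^\lambda(z)}{V^\lambda(x)} .$$
\item The ratio $\PP(\tau_z=n-s)/\PP(\tau_x=n)$ has the same limit, with $\lambda=\lambda(0)$.
\item For every integer $y\ge0$, with $\lambda=\lambda(0)$,
$$n\,\PP(D_n\le x\mid x+X_n=y)\longrightarrow V^\lambda(x)\,\widehat V^\lambda(y).$$
\end{enumerate}
\end{corollary}

\begin{proof}
We first check that
\begin{equation}\label{local}
\PP^\lambda(x+X_n=y_n)=e^{-o(n)} .
\end{equation}
By Cram\'er's theorem, for every $\varepsilon>0$,
$$\PP(|X_m-mv|<\varepsilon m)\ge\exp\big(m(\log\varphi(\lambda)-\lambda v)-o(m)\big).$$
Some finite part of the support is aperiodic and has $v$ inside its convex hull. Using it, one can correct a discrepancy of order $\varepsilon n$ exactly in $O(\varepsilon n)$ further steps, at a cost $e^{-O(\varepsilon n)}$. This proves \eqref{local}. Statement (3) is now Theorem \ref{ballot} under $\PP^\lambda$, since bridges have the same law under $\PP$ and $\PP^\lambda$.

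The term $u=0$ in \eqref{cycle} and the estimate \eqref{local} show that Theorem \ref{main} applies under $\PP^\lambda$, with the weights $\one_{\{x+X_n=y_n\}}$. Taking $F=\one_{\{x+X_s=z\}}$ gives (1) whenever $q_s(x,z)>0$. This holds for all large $s$: take any sequence of $s$ steps from $x$ to $z$, and put the positive steps first. For a general $s$, compare both the numerator and the denominator with $q_{n-s'}(0,y_n)$, where $s'$ is large.

For (2), let $\lambda=\lambda(0)$ and $g(y)=e^{-\lambda y}\,\PP(X_1<-y)$ for $y\ge0$. Then
$$\PP(\tau_x=n+1)=\varphi(\lambda)^n\,e^{\lambda x}\,\EE^\lambda[g(x+X_n);\,D_n\le x].$$
We have $g(0)>0$. Also $g\le1$: this is clear if $\lambda\ge0$, and for $\lambda<0$ it follows from Markov's inequality and $\varphi(\lambda)\le1$. By \eqref{local} with $y_n=0$, Theorem \ref{main} applies again, and we conclude as for (1).
\end{proof}

Statement (1) identifies the limits of the space-time Martin kernel in all interior directions, without the exponential moments assumed in \cite{AD2}. Statement (2) removes the assumptions on the drift and on the tail made in \cite{D2}.

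\subsection{The case of the draw-down}

We finally return to the identity \eqref{master}. Suppose that $X$ does not drift to $-\infty$, so that $\theta=0$. The following construction is known in the stable case \cite{YYY}, and we include the short general argument.

\begin{proposition}\label{Q}
There is a unique measure $\QQ$ on the canonical space such that $\QQ(D_\infty=\infty)=0$ and, for all $x\ge0$, $s\in\TT$ and $\Lambda\in\FF_s$,
$$\QQ(\Lambda,\ D_\infty\le x)=\EE[\one_\Lambda\,V(x+X_s);\,D_s\le x].$$
It is $\sigma$-finite, and $\QQ(\Lambda,\ D_\infty=D_s)=\EE[\one_\Lambda\,V(U_s)]$.
\end{proposition}

\begin{proof}
By Remark \ref{mass}, $V(x+X_s)\one_{\{D_s\le x\}}$ is a martingale. It defines a finite measure $\QQ_x$ on the canonical space (see \cite[Section 2.1]{NN}). For $x<x'$, $t\ge s$ and $\Lambda\in\FF_s$,
$$\QQ_{x'}(\Lambda,\ D_t\le x)-\QQ_x(\Lambda)=\EE\big[\one_\Lambda\big(V(x'+X_t)-V(x+X_t)\big);\,D_t\le x\big].$$
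The integrand is bounded by $V(x'-x)$, because renewal functions are subadditive. If $X$ oscillates, then $\PP(D_t\le x)\to0$. If $X$ drifts to $+\infty$, then $V$ is bounded and the integrand tends to zero. In both cases we get $\QQ_x=\QQ_{x'}(\,\cdot\,,D_\infty\le x)$. The increasing limit of the $\QQ_x$ is therefore the required measure, and it is clearly unique. For the last formula, restrict to a bounded range of $D_s$, approximate $D_s$ from above by dyadic levels $x$, and use the right-continuity of $V$.
\end{proof}

The last formula is \eqref{master} for $Y=V(U)$, where $g$ is the time at which $X$ attains its overall infimum. If $X$ is a martingale without negative jumps, then $V$ is linear, and by \cite[Proposition 2.8]{NN} the measure $\QQ$ is, up to a constant, the one which \cite{NN} associates with $U$.

Theorem \ref{main} thus states that all the penalisations by $g_t(X_t)\one_{\{D_t\le x\}}$ of subexponential cost converge to the same probability $\QQ(\,\cdot\mid D_\infty\le x)$. Integrating over $x$ gives a penalisation theorem at deterministic times for every process of this subsection.

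\begin{corollary}
Let $\nu$ be a nonzero finite measure on $(0,\infty)$ with bounded support, and let $f(a)=\nu([a,\infty))$. If $X$ does not drift to $-\infty$, then
$$\frac{f(D_t)}{\EE[f(D_t)]}\,.\,\PP\;\underset{t\to\infty}{\longrightarrow}\;\frac{f(D_\infty)}{\QQ[f(D_\infty)]}\,.\,\QQ$$
in total variation on every $\FF_s$.
\end{corollary}

\begin{proof}
Let $\nu$ be carried by $(0,x_0]$. By Theorem \ref{survival} and \eqref{ratio}, for each $x\in(0,x_0]$ the measure $\PP(\,\cdot\,,D_t\le x)/\PP(D_t\le x_0)$ converges to $\QQ(\,\cdot\,,D_\infty\le x)/V(x_0)$, in total variation on $\FF_s$. All these measures have mass at most one, so we may integrate with respect to $\nu(dx)$ and then normalise.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD1} L. Alili and R. A. Doney, \emph{Wiener--Hopf factorization revisited and some applications}, Stochastics Stochastics Rep. \textbf{66} (1999), 87--102.

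\bibitem{AD2} L. Alili and R. A. Doney, \emph{Martin boundaries associated with a killed random walk}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{37} (2001), 313--338.

\bibitem{BD1} J. Bertoin and R. A. Doney, \emph{On conditioning a random walk to stay nonnegative}, Ann. Probab. \textbf{22} (1994), 2152--2167.

\bibitem{BD2} J. Bertoin and R. A. Doney, \emph{Some asymptotic results for transient random walks}, Adv. Appl. Probab. \textbf{28} (1996), 207--226.

\bibitem{CC} F. Caravenna and L. Chaumont, \emph{An invariance principle for random walk bridges conditioned to stay positive}, Electron. J. Probab. \textbf{18} (2013), no. 60.

\bibitem{CD} L. Chaumont and R. A. Doney, \emph{On L\'evy processes conditioned to stay positive}, Electron. J. Probab. \textbf{10} (2005), 948--961.

\bibitem{CE} K. L. Chung and P. Erd\H{o}s, \emph{Probability limit theorems assuming only the first moment. I}, Mem. Amer. Math. Soc. \textbf{6} (1951).

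\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large deviations techniques and applications}, 2nd ed., Springer, 1998.

\bibitem{DS} D. Denisov and V. Shneer, \emph{Asymptotics for the first passage times of L\'evy processes and random walks}, J. Appl. Probab. \textbf{50} (2013), 64--84.

\bibitem{DW} D. Denisov and V. Wachtel, \emph{Fluctuations of discrete-time random walks}, arXiv:2602.18081.

\bibitem{D1} R. A. Doney, \emph{On the asymptotic behaviour of first passage times for transient random walk}, Probab. Theory Related Fields \textbf{81} (1989), 239--246.

\bibitem{D2} R. A. Doney, \emph{The Martin boundary and ratio limit theorems for killed random walks}, J. London Math. Soc. \textbf{58} (1998), 761--768.

\bibitem{E} P. Erd\H{o}s, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. \textbf{51} (1945), 898--902.

\bibitem{GM} J. Gonz\'alez C\'azares and A. Mijatovi\'c, \emph{Convex minorants and the fluctuation theory of L\'evy processes}, ALEA \textbf{19} (2022), 983--999.

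\bibitem{H} K. Hirano, \emph{L\'evy processes with negative drift conditioned to stay positive}, Tokyo J. Math. \textbf{24} (2001), 291--308.

\bibitem{I} D. L. Iglehart, \emph{Random walks with negative drift conditioned to stay positive}, J. Appl. Probab. \textbf{11} (1974), 742--751.

\bibitem{K} H. Kesten, \emph{A ratio limit theorem for (sub) Markov chains on $\{1,2,\dots\}$ with bounded jumps}, Adv. Appl. Probab. \textbf{27} (1995), 652--691.

\bibitem{KP} A. E. Kyprianou and Z. Palmowski, \emph{Quasi-stationary distributions for L\'evy processes}, Bernoulli \textbf{12} (2006), 571--581.

\bibitem{MRY} D. Madan, B. Roynette and M. Yor, \emph{From Black--Scholes formula, to local times and last passage times for certain submartingales}, preprint, 2008.

\bibitem{NN} J. Najnudel and A. Nikeghbali, \emph{On some universal $\sigma$-finite measures and some extensions of Doob's optional stopping theorem}, arXiv preprint, June 2009.

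\bibitem{NN2} J. Najnudel and A. Nikeghbali, \emph{On penalisation results related with a remarkable class of submartingales}, arXiv:0911.4365.

\bibitem{NRY} J. Najnudel, B. Roynette and M. Yor, \emph{A global view of Brownian penalisations}, MSJ Memoirs \textbf{19}, 2009.

\bibitem{PU} J. Pitman and G. Uribe Bravo, \emph{The convex minorant of a L\'evy process}, Ann. Probab. \textbf{40} (2012), 1636--1674.

\bibitem{Sa} K. Sato, \emph{L\'evy processes and infinitely divisible distributions}, Cambridge University Press, 1999.

\bibitem{Sp} F. Spitzer, \emph{A combinatorial lemma and its application to probability theory}, Trans. Amer. Math. Soc. \textbf{82} (1956), 323--339.

\bibitem{St} C. Stone, \emph{Ratio limit theorems for random walks on groups}, Trans. Amer. Math. Soc. \textbf{125} (1966), 86--100.

\bibitem{TY} S. Takeda and K. Yano, \emph{Local time penalizations with various clocks for L\'evy processes}, arXiv:2203.08428.

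\bibitem{YYY} K. Yano, Y. Yano and M. Yor, \emph{Penalisation of a stable L\'evy process involving its one-sided supremum}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{46} (2010), 1042--1054.

\end{thebibliography}
\end{document}
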